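# Constantly Many Randomized Hadamard Transforms Imitate a Random Unitary

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a product $HD_r\cdots HD_1$ of a constant number of Hadamard transforms and independent random diagonal matrices can replace a Haar distributed unitary. With random phases, three rounds are indistinguishable from Haar measure for quantum algorithms that make $N^{c}$ adaptive queries. Five rounds remain so when the inverse, transpose and conjugate may also be queried. This proves the conjecture of Ji, Liu and Song on the phase–Hadamard construction of pseudorandom unitaries, and it holds for every complex Hadamard matrix. With random signs, three rounds followed by the restriction to any fixed set of coordinates give a Johnson-Lindenstrauss embedding of optimal dimension, for failure probabilities down to $\exp(-c(\epsilon N)^{1/3})$. Counterexamples show that two rounds fail in both settings and that the exponent $1/3$ is sharp.

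## 1 Introduction

Uniformly random rotations are a basic tool in dimension reduction and in quantum information, but in dimension $N$ they take about $N^2$ operations to apply. Both fields have arrived at the same substitute,
$$U_r=HD_r\,HD_{r-1}\cdots HD_1, \tag{1}$$
where $H$ is a Walsh–Hadamard or Fourier matrix and the $D_l$ are independent diagonal matrices of random signs or phases. One round costs $O(N\log N)$ classical operations, or $\operatorname{polylog}N$ quantum gates if the phases are pseudorandom. The question is whether a *constant* number of rounds is enough.

Our approach to this question has a loose parallel in the work of Bamberger, Krahmer and Ward [5] on embeddings with Kronecker structure, which extends [14]. There, a chaos in several independent sign vectors is split into pieces. In the directions where a piece is sparse, it is bounded deterministically through the norms of small submatrices, that is, through the restricted isometry property (RIP). In the other directions it is compared with a Gaussian chaos. The entries of (1) are linear in the Kronecker product of the $r$ diagonals, and our proofs also bound sparse pieces through the norms of small submatrices.

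### 1.1 Background and prior work

Ji, Liu and Song [13] introduced *pseudorandom unitaries*: efficiently implementable random unitaries that no efficient quantum algorithm can tell from Haar measure. They conjectured that (1), with pseudorandom phases and constant $r$, is an example.

Nakata, Hirche, Koashi and Winter [19] had shown that such products approximate the first $t$ moments of Haar measure. Their number of rounds grows linearly with $t$, and $t$ is at most logarithmic in $N$. Pseudorandom unitaries were later obtained from a different construction, which also uses a random permutation and random Clifford unitaries. Metger, Poremba, Sinha and Yuen [17] treated parallel queries, and Ma and Huang [16] treated adaptive and inverse queries. Transposed and conjugate queries were added in [20]. We are not aware of an earlier proof for the construction (1).

In dimension reduction, the transform $HD_1$ goes back to Ailon and Chazelle [1], and $HD_3HD_2HD_1$ is widely used as a heuristic random rotation, see for example [4]. Ailon and Liberty [2] obtained the optimal Johnson-Lindenstrauss (JL) dimension by following several rounds with a dual BCH code matrix. Ailon and Rauhut [3] proved the RIP for products like (1) followed by a selection of coordinates. Through [14], this gives JL embeddings whose dimension exceeds the optimal $\epsilon^{-2}\log(1/\eta)$ by a factor $\log N$.

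### 1.2 Contributions of this work

Our main result, Theorem 2.2, proves the conjecture of Ji, Liu and Song with $r=3$. With $r=5$ it also covers inverse, transposed and conjugate queries. No group structure of $H$ is used. Theorem 2.4 is the classical counterpart. It removes the factor $\log N$ and identifies the exact additional error for every odd $r\ge3$.

Section 2 contains the statements and Section 3 the tools and an outline. The proofs follow in Section 4. Section 5 shows that the number three is minimal and that Theorem 2.4 is sharp.

### 1.3 Related work

Expanding a quantum state in the characters of a random oracle is Zhandry's compressed oracle method [24]. Our Gaussian models are versions of the path-recording oracles of Ma and Huang [16]. The invariance argument in Lemma 4.2, and the use of outer random layers to prevent collisions, also come from [16]. The new step is to show that three diagonal matrices retain the pairing of inputs with outputs, a task performed there by the random permutation.

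The $\ell_4$ recursion in Section 4.5 is that of [2]. The lower bound for embeddings uses indicator vectors of subspaces, as in [5, 7]. Subspace embeddings with two rounds and *randomly* sampled coordinates were recently studied by Yang [22].

### 1.4 Notation

Throughout, $N\ge4$, and $H$ is any *Hadamard matrix*, meaning a unitary $N\times N$ matrix whose entries have modulus $N^{-1/2}$. The diagonal matrix with diagonal $a$ is $D_a$. In (1), $D_l=D_{\xi^{(l)}}$, where all entries of all $\xi^{(l)}$ are independent and uniform on the $q$-th roots of unity. Monomials in these entries, with exponents taken modulo $q$, are called *characters*. They form an orthonormal basis of $L_2$.

We write $\|\cdot\|$ for Hilbert space norms and operator norms, $\|\cdot\|_F$ for the Frobenius norm and $\|\cdot\|_{\rm tr}$ for the trace norm. The symbols $\lesssim$ and $O(\cdot)$ hide absolute constants, which may depend on $r$ in Sections 4.5 and 5.

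## 2 Main result

**Definition 2.1.** A *$t$-query algorithm* starts from a unit vector in $\mathbb C^N\otimes\mathcal A$, where $\mathcal A$ has arbitrary finite dimension. It applies fixed unitaries alternating with $t$ queries $O\otimes E+I\otimes(I-E)$, where $E$ is an orthogonal projection on $\mathcal A$. In a *forward* algorithm, $O=U$ in every query. In a *strong* algorithm, each $O$ is one of $U,U^*,U^T,\overline U$.

Let $\Psi(U)$ be the final vector. The *advantage* against a random unitary $U$ is
$$\big\|\mathbb E\,\Psi(U)\Psi(U)^*-\mathbb E\,\Psi(U')\Psi(U')^*\big\|_{\rm tr},$$
where $U'$ is Haar distributed on the unitary group.

The advantage bounds the difference of the acceptance probabilities for every final measurement.

**Theorem 2.2.** *There is an absolute constant $C$ such that the following holds for every Hadamard matrix $H$ and every $t\ge1$.*

*(a) If $q>t$, every forward $t$-query algorithm has advantage at most $Ct^3N^{-1/3}$ against $U_3$.*

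*(b) If $q\ge3$, every strong $t$-query algorithm has advantage at most $Ct^2N^{-1/6}$ against $U_5$.*

The case $q=2$ has to be excluded, since real matrices can be distinguished from Haar unitaries [11].

**Corollary 2.3.** *Let $N=q=2^n$ and let $H$ be the Walsh–Hadamard matrix. Put $\xi^{(l)}_x=\exp(2\pi i f_{k_l}(x)/N)$, where $f$ is a quantum-secure pseudorandom function and the keys $k_l$ are independent. Then $U_3$ is a pseudorandom unitary, and $U_5$ is pseudorandom against strong algorithms.*

Indeed, each diagonal matrix or its inverse can be applied with two evaluations of $f_{k_l}$. Replacing these functions by random ones therefore has a negligible effect on an efficient algorithm, and Theorem 2.2 applies with $t=\operatorname{poly}(n)$. Suitable $f$ exist if quantum-secure one-way functions do [23].

For the second result, fix $\Omega\subset[N]$ with $|\Omega|=m$, and let $P$ be the restriction to $\Omega$. For a unit vector $x$ put
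$$Y_r=\frac Nm\|PU_rx\|^2-1 .$$

**Theorem 2.4.** *Let $q=2$, $r=2j+1\ge3$, $2\le p\le m$ and $p^2\log^5N\le N$. Then, for all $H$, $\Omega$ and $x$,*
$$\|Y_r\|_{L_p}\le C(r)\Big(\sqrt{p/m}+\Lambda\Big),\qquad \Lambda=\Big(\frac{p^2}N\Big)^{j}\min\Big\{p,\frac Nm\Big\}.$$

Markov's inequality with $p=\log(1/\eta)$ gives the JL property. The condition $p^2\log^5N\le N$ holds automatically if $c(r)$ below is small.

**Corollary 2.5.** *Let $q=2$, $r=2j+1\ge3$ and $0<\epsilon<1$. If*
$$m\ge C(r)\,\epsilon^{-2}\log\tfrac1\eta\quad\text{and}\quad 2\le\log\tfrac1\eta\le c(r)\,(\epsilon N^j)^{1/r},$$
*then $\mathbb P(|Y_r|>\epsilon)\le\eta$.*

## 3 Preliminaries and proof overview

All sparse pieces are controlled by one estimate:
$$\|D_aHD_b\|\le\|D_aHD_b\|_F=\|a\|\,\|b\|/\sqrt N. \tag{2}$$
In particular, an $s\times s'$ submatrix of $H$ has norm at most $\sqrt{ss'/N}$.

The proof of Theorem 2.2 uses no outside results. For Theorem 2.4 we need the two below. Let
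$$K=\{a\in\mathbb R^N:\|a\|_\infty\le1,\ \|a\|\le\sqrt p\}.$$

**Theorem 3.1** ([9], see also [15]). *For a seminorm $F$ on $\mathbb R^N$, a Rademacher vector $\xi$ and $p\ge2$,*
$$\|F(\xi)\|_{L_{2p}}\lesssim\mathbb EF(\xi)+\sup_{a\in K}F(a).$$

**Theorem 3.2** ([6]). *Let $A_k\in\mathbb C^{m\times N}$, $m\le N$, be pairwise orthogonal in the Frobenius inner product. Suppose that $\sum A_kA_k^*$ and $\sum A_k^*A_k$ have norm at most $\sigma^2$. Then, for a Rademacher vector $\xi$,*
$$\mathbb E\Big\|\sum_k\xi_kA_k\Big\|\lesssim\sigma+(\log N)^{3/2}\max_k\|A_k\|_F .$$

This is the Gaussian norm bound of [6], combined with the usual comparison of Rademacher and Gaussian averages.

### 3.1 Proof overview

Consider three rounds $M=D_\gamma HD_\beta HD_\alpha$. Their entries are
$$\sqrt N\,M_{zx}=\gamma_z\alpha_x\sum_y\phi_{zx}(y)\beta_y,\qquad \phi_{zx}(y)=\sqrt N\,H_{zy}H_{yx}. \tag{3}$$
If either $x$ or $z$ is fixed, the vectors $\phi_{zx}$ form an orthonormal basis of $\mathbb C^N$. Such arrays are known as quantum Latin squares [18].

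In a product of $t$ entries, the phases $\gamma$ and $\alpha$ determine the sets $Z$ and $X$ of rows and columns that occur. Only the at most $t^2$ vectors $\phi_{zx}$ with $(z,x)\in Z\times X$ then matter. If these are almost orthonormal, the sums in (3) behave like independent Gaussian variables. So we need a restricted isometry estimate on product sets.

An adaptive algorithm can violate this estimate by choosing later columns in terms of earlier rows. In part (a) we therefore use it one row at a time, and discard the exceptional terms with (2). In part (b), two outer rounds make the exceptional product sets rare.

For Theorem 2.4, the set $K$ is the dual form of a splitting like that in [5, 14]. Up to constants, $\sup_{a\in K}\langle a,v\rangle$ is the $\ell_1$ norm of the $p$ largest entries of $v$ plus $\sqrt p$ times the $\ell_2$ norm of the others. Each sign vector is either averaged or replaced by an element of $K$. By (2), two consecutive replacements gain a factor $p/\sqrt N$.

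## 4 Main proofs

### 4.1 Lemma for RIP matrices

**Lemma 4.1.** *Let $k\le t$. Let $\Phi_1,\dots,\Phi_k$ have $N$ rows, at most $t^2$ columns and entries of modulus $N^{-1/2}$, and suppose that $\|\Phi_i^*\Phi_i-I\|\le\theta\le1/t$. For a tensor $T$, put $S=(\Phi_1\otimes\dots\otimes\Phi_k)T$. Then*
$$\Big(1-t\theta-\frac{2t^4}N\Big)\|T\|^2\le\sum_{y_1,\dots,y_k\text{ distinct}}|S_y|^2\le(1+2t\theta)\|T\|^2 .$$

*Proof.* The full sum $\|S\|^2$ lies between $(1-\theta)^t\|T\|^2$ and $(1+\theta)^t\|T\|^2$. For any matrix $B$, the Cauchy–Schwarz inequality gives
$$\sum_y|(\Phi_1B\Phi_2^T)_{yy}|^2\le\frac{t^2}N\|\Phi_1B\|_F^2 .$$
Hence the tuples with $y_1=y_2$ contribute at most $(t^2/N)(1+\theta)^{t-1}\|T\|^2\le e\,t^2N^{-1}\|T\|^2$. The same holds for each of the at most $t^2/2$ pairs of positions. ∎

### 4.2 Notation for polynomials

Let $G=(g_{zx})$ and $G'=(h_{zx})$ be $N\times N$ matrices of variables, and let $\mathcal F$ be the space of polynomials in them. We give $\mathcal F$ the $L_2$ inner product for independent standard complex Gaussian variables. Monomials are then orthogonal, and the squared norm of a monomial is the product of the factorials of its exponents. The adjoint of multiplication by a variable is differentiation in that variable.

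A polynomial of *bidegree* $(a,b)$ has a unique representation
$$f=\frac1{\sqrt{a!\,b!}}\sum T_{(z_1,x_1),\dots,(z_{a+b},x_{a+b})}\prod_{i\le a}g_{z_ix_i}\prod_{i>a}h_{z_ix_i},$$
with $T$ symmetric in its $g$-slots and in its $h$-slots. We have $\|f\|=\|T\|$. We call $z_i$ the row and $x_i$ the column of slot $i$.

Let $L$ be multiplication by $G/\sqrt N$ on $\mathbb C^N\otimes\mathcal F$. Then
$$(L^*L\psi)_x=\psi_x+\frac1N\sum_{z,x'}g_{zx'}\,\partial_{g_{zx}}\psi_{x'} .$$
On bidegree $(a,b)$, the last sum consists of $a$ operators, each exchanging the index of $\mathbb C^N$ with the column of one slot. Therefore
$$\|L^*L-I\|\le t/N\quad\text{on polynomials of degree at most }t. \tag{4}$$

Operators act as the identity on tensor factors that are not mentioned. For $\psi$ in $\mathbb C^N\otimes\mathcal A\otimes\mathcal F$ or in $\mathbb C^N\otimes\mathcal A\otimes L_2$, put $\rho(\psi)=\mathbb E\,\psi\psi^*$. We use two elementary facts. First,
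$$\|\rho(\psi)-\rho(\psi')\|_{\rm tr}\le(\|\psi\|+\|\psi'\|)\,\|\psi-\psi'\|. \tag{5}$$
Second, let $J$ be a linear map with $\|Jf\|^2\le(1+\delta)\|f\|^2$ on a space containing the coordinates of $\psi$. Testing against vectors shows that $\rho(J\psi)\preceq(1+\delta)\rho(\psi)$, so
$$\|\rho(J\psi)-\rho(\psi)\|_{\rm tr}\le(1+2\delta)\|\psi\|^2-\|J\psi\|^2. \tag{6}$$

For a unitary $S$, the substitution $\sigma_Sf=f(SG,\overline SG')$ is unitary on $\mathcal F$ and fixes the constant $1$. A *model* assigns operators $V_1,\dots,V_4$ on $\mathbb C^N\otimes\mathcal F$ to the queries $U,U^*,U^T,\overline U$, such that conjugation by $\sigma_S$ turns them into $SV_1$, $V_2S^*$, $V_3S^T$, $\overline SV_4$. For forward algorithms only $V_1$ is needed, and $V_1=L$ is a model. The *model output* $\psi$ is obtained by running the algorithm with these operators, starting with the polynomial $1$.

**Lemma 4.2.** *Fix a model and a random unitary $U$. Suppose that $\|\rho(\Psi(U))-\rho(\psi)\|_{\rm tr}\le\delta$ for all forward (respectively strong) $t$-query algorithms. Then their advantage against $HU$ is at most $2\delta$.*

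*Proof.* Running an algorithm on $SU$ is the same as running a modified algorithm on $U$. The model output of the modified algorithm is $\sigma_S\psi$, and $\rho(\sigma_S\psi)=\rho(\psi)$. So $\rho(\Psi(SU))$ is within $\delta$ of $\rho(\psi)$ for every $S$. Apply this once with $S=H$, and once averaged over a Haar distributed $S$. ∎

### 4.3 Proof of Theorem 2.2(a)

Write $U_3=HM$ with $M$ as in (3). Put $\theta=N^{-1/3}$ and $\delta=t^2N^{-1/3}$. We may assume that $t\delta$ is below a small absolute constant.

#### 4.3.1 Splitting up a query

For $Z,X\subset[N]$ with $X\ne\emptyset$, let $\Pi_{Z,X}$ be the orthogonal projection onto the span of $\{\phi_{zx}:z\in Z,\ x\in X\}$. Call $z$ *isolated from* $(Z,X)$ if
$$\sum_{x\in X}\|\Pi_{Z,X}\phi_{zx}\|^2\le\theta .$$
This forces $z\notin Z$, and it remains true when $Z$ and $X$ shrink. For fixed $x$ the $\phi_{zx}$ form an orthonormal basis, so the left side sums over $z$ to at most $|Z||X|^2$. If $|Z|,|X|\le t$, then at most $t^3/\theta$ indices are not isolated.

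Call a monomial *good* if it can be ordered as $g_{z_1x_1}\cdots g_{z_kx_k}$ with each $z_i$ isolated from $(\{z_1,\dots,z_{i-1}\},\{x_1,\dots,x_i\})$. Good monomials have distinct rows, and their divisors are good. Let $\mathcal G$ be the span of the good monomials of degree at most $t$.

For a good monomial $\mu$ of degree less than $t$, with row set $Z$ and column set $X$, define
$$L^\circ(e_x\otimes\mu)=N^{-1/2}\sum_{z\text{ isolated from }(Z,X\cup\{x\})}e_z\otimes g_{zx}\mu .$$
In $(L-L^\circ)\psi$, a given $e_z\otimes\mu'$ arises from at most two pairs $(x,\mu)$, and $\|\mu'\|^2\le2$. Hence, on this domain,
$$\|L-L^\circ\|\le2\sqrt{t^3/(\theta N)}\le2\delta. \tag{7}$$

We split the true query in the same way. Since $q>t$, the vectors $e_y\otimes\alpha^u\beta^v\gamma^w$ are orthonormal when $u,v,w\in\mathbb N_0^N$ each have sum at most $t$. Let $F_1$ be the projection onto those with $y\notin\operatorname{supp}v$. Let $F_2$ be the projection onto those with $y$ isolated from $(\operatorname{supp}w,\operatorname{supp}u)$. Put $M^\circ=D_\gamma F_2HD_\beta F_1HD_\alpha$, so that
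$$M-M^\circ=D_\gamma HD_\beta\,(I-F_1)HD_\alpha+D_\gamma\,(I-F_2)HD_\beta\,F_1HD_\alpha .$$

Consider inputs of degree less than $t$ in each of $\alpha,\beta,\gamma$. After $D_\alpha$ is applied, the coefficient vector of a character $\alpha^u\beta^v\gamma^w$ is supported in $\operatorname{supp}u$, so it is $t$-sparse. On this vector, $(I-F_1)H$ acts through a submatrix of size at most $t\times t$. Likewise, after $D_\beta$ it is supported in $\operatorname{supp}v$, and $(I-F_2)H$ acts through a submatrix of size at most $(t^3/\theta)\times t$. By (2),
$$\|M-M^\circ\|\le\frac t{\sqrt N}+\frac{t^2}{\sqrt{\theta N}}\le2\delta. \tag{8}$$

#### 4.3.2 Comparing the main parts

Define a linear map $J:\mathcal G\to L_2$ by
$$J\prod_{i\le k}g_{z_ix_i}=\prod_{i\le k}\gamma_{z_i}\alpha_{x_i}\sum_{y_1,\dots,y_k\text{ distinct}}\ \prod_{i\le k}\phi_{z_ix_i}(y_i)\beta_{y_i}.$$
By (3) and the definitions of $F_1$ and $F_2$, we have $M^\circ J=JL^\circ$.

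**Lemma 4.3.** *For all $f\in\mathcal G$, $\|Jf\|^2\le(1+t\theta)^t\|f\|^2$.*

*Proof.* Monomials that differ in their set of rows or their multiset of columns have orthogonal images. We may therefore assume that these data are the same for all monomials of $f$. Let $k$ be their degree and $Z,X$ their row and column sets.

Let $\tilde f$ be obtained from $f$ by substituting $\ell_{zx}=\sum_y\phi_{zx}(y)b_y$ for $g_{zx}$, where the $b_y$ are new independent complex Gaussian variables. Up to a character in $\alpha,\gamma$, the function $Jf$ is the multilinear part of $\tilde f$ evaluated at $\beta$. Thus $\|Jf\|\le\|\tilde f\|$. We show by induction on $k$ that $\|\tilde f\|^2\le(1+t\theta)^k\|f\|^2$. This is clear for $k=0$.

For $k\ge1$, goodness of any one monomial provides a $z\in Z$ that is isolated from $(Z\setminus\{z\},X)$. Write $f=\sum_{x\in X}g_{zx}f_x$. Then $\|f\|^2=\sum_x\|f_x\|^2$, and the induction hypothesis applies to each $f_x$.

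Let $\partial_x$ be the adjoint of multiplication by $\ell_{zx}$. These linear forms are orthonormal, so the product rule and the Cauchy–Schwarz inequality give
$$\|\tilde f\|^2=\sum_x\|\tilde f_x\|^2+\sum_{x,x'}\langle\partial_{x'}\tilde f_x,\partial_x\tilde f_{x'}\rangle\le\sum_x\|\tilde f_x\|^2+\sum_{x,x'}\|\partial_{x'}\tilde f_x\|^2 .$$
Each $\tilde f_x$ has degree at most $t$ and involves only linear forms from the range of $\Pi_{Z\setminus\{z\},X}$. Hence
$$\|\partial_{x'}\tilde f_x\|^2\le t\,\|\Pi_{Z\setminus\{z\},X}\phi_{zx'}\|^2\,\|\tilde f_x\|^2 .$$
Since $z$ is isolated, summing over $x'$ gives $\|\tilde f\|^2\le(1+t\theta)\sum_x\|\tilde f_x\|^2$. ∎

#### 4.3.3 Completing the proof

Let $\Psi,\Psi^\circ,\psi,\psi^\circ$ be the outputs of an algorithm run with $M,M^\circ,L,L^\circ$, respectively. Summing the errors (7) and (8) over the queries and using (4), we get
$$\|\Psi-\Psi^\circ\|+\|\psi-\psi^\circ\|\lesssim t\delta,$$
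and all four vectors have norm $1+O(t\delta)$. Moreover, $\Psi^\circ=J\psi^\circ$. By (5), (6) and Lemma 4.3,
$$\|\rho(\Psi)-\rho(\psi)\|_{\rm tr}\lesssim t\delta+t^2\theta\lesssim t^3N^{-1/3}.$$
Lemma 4.2 finishes the proof. ∎

### 4.4 Proof of Theorem 2.2(b)

Write $U_5=HU$ and $U=AMB$, where $A=D_5H$, $B=HD_1$ and $M$ is as in (3). In this subsection, put $\theta=tN^{-1/3}$ and $\tau=t^2N^{-1/3}$. We may assume that $t\sqrt\tau$ is below a small absolute constant. All polynomials have degree at most $t$.

#### 4.4.1 The model

Define
$$\Gamma_{zz'}=N^{-1/2}\sum_x\partial_{g_{zx}}\partial_{h_{z'x}},\qquad\Gamma'_{xx'}=N^{-1/2}\sum_z\partial_{g_{zx}}\partial_{h_{zx'}},$$
$$\Delta(f)^2=\sum_{z,z'}\|\Gamma_{zz'}f\|^2+\sum_{x,x'}\|\Gamma'_{xx'}f\|^2 .$$
Call $f$ *harmonic* if $\Delta(f)=0$, and let $\Pi$ be the orthogonal projection onto the harmonic polynomials.

In terms of the tensor of $f$, we have $\Delta(f)^2=\sum_{\mathsf E}\|\mathsf ET\|^2$. Here $\mathsf E$ runs over the projections onto $N^{-1/2}\sum_ke_k\otimes e_k$ that act on the two rows, or on the two columns, of one $g$-slot and one $h$-slot. These projections commute with $\sigma_S$, and hence so does $\Pi$.

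Each $\mathsf E$ commutes with all but at most $t$ of the others. For an exceptional pair, $\|\mathsf E\mathsf E'\|=1/N$, so $\mathsf E\mathsf E'+\mathsf E'\mathsf E\succeq-(\mathsf E+\mathsf E')/N$. Expanding the square, as in [10], gives $(\sum\mathsf E)^2\succeq(1-t/N)\sum\mathsf E$. Therefore
$$\|f-\Pi f\|\le2\Delta(f). \tag{9}$$

To the queries $O=U,\ U^*,\ U^T,\ \overline U$ we assign, in this order, the pairs of multiplication operators
$$\sqrt N\,(L,R)=(G,G'^T),\quad(G'^T,G),\quad(G^T,G'),\quad(G',G^T).$$
Under the substitution $G=\sqrt NU$, $G'=\sqrt N\,\overline U$, the pair $(L,R)$ becomes $(O,O^*)$. All these operators satisfy (4). In each case put
$$V=\Pi\big(L(I-RR^*)+R^*\big).$$
This is a model. In the first case, for example, conjugation by $\sigma_S$ sends $(L,R)$ to $(SL,RS^*)$ and hence $V$ to $SV$. The other cases are checked in the same way.

**Lemma 4.4.** *Let $\psi$ be a harmonic unit vector of degree less than $t$. Put $\varphi=R^*\psi$ and $\psi_0=\psi-R\varphi$. Then $\Delta(\varphi)=0$ and $\Delta(R\varphi)+\Delta(L\psi_0)\lesssim t/N$.*

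*Proof.* The four cases differ by transposition and by exchanging $G$ with $G'$. Both operations preserve $\Delta$, so we treat the first case. The product rule gives
$$\Gamma_{zz'}(L\chi)_w=(L\Gamma_{zz'}\chi)_w+\mathbf 1_{z=w}N^{-1/2}(R^*\chi)_{z'},$$
$$\Gamma'_{xx'}(L\chi)_w=(L\Gamma'_{xx'}\chi)_w+N^{-1}\partial_{h_{wx'}}\chi_x .$$
Consequently,
$$\Delta(L\chi)\le2\Delta(\chi)+\|R^*\chi\|+\frac{\sqrt t}N\|\chi\|, \tag{10}$$
and the same holds with $L$ and $R$ exchanged.

Derivatives commute, so $\varphi$ is harmonic. Also $(L^*\varphi)_x=N^{-1/2}\sum_{x'}\Gamma'_{xx'}\psi_{x'}=0$. The exchanged form of (10) now gives $\Delta(\psi_0)=\Delta(R\varphi)\lesssim\sqrt t/N$. Finally, $\|R^*\psi_0\|=\|(I-R^*R)\varphi\|\lesssim t/N$, and (10) bounds $\Delta(L\psi_0)$. ∎

#### 4.4.2 Application of Lemma 4.1

Let $\Phi_{Z,X}$ be the matrix with columns $\phi_{zx}$ for $(z,x)\in Z\times X$. Call $(Z,X)$ *regular* if $\|\Phi_{Z,X}^*\Phi_{Z,X}-I\|\le\theta$. Regularity passes to subsets.

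Let $Q_{a,b}$ be the orthogonal projection in $L_2$ onto the characters with the following two properties.

- Each of $\alpha,\beta,\gamma$ has exactly $a$ exponents $+1$, exactly $b$ exponents $-1$, and no other nonzero exponents.
- The pair $(Z,X)$ of positions of $+1$ in $\gamma$ and $\alpha$ is regular, and so is the pair $(Z',X')$ of positions of $-1$.

There is no condition on $\xi^{(1)}$ and $\xi^{(5)}$. Note that $+1\ne-1$ modulo $q$. For $f$ of bidegree $(a,b)$ define
$$Jf=Q_{a,b}\big[f(\sqrt NU,\sqrt N\,\overline U)\big],$$
and extend $J$ linearly.

**Lemma 4.5.** $(1-7\tau)\|f\|^2-\Delta(f)^2\le\|Jf\|^2\le(1+2\tau)\|f\|^2$.

*Proof.* All terms are additive over bidegrees. So let $f$ have bidegree $(a,b)$, with tensor $T$ of norm one. Let $T'$ be the tensor of $f(AGB,\overline AG'\overline B)$. It arises from $T$ by applying $H^TD_5$ to each row index and $HD_1$ to each column index, with complex conjugates in the $h$-slots.

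Call an index tuple *admissible* if all its rows are distinct, all its columns are distinct, and the pairs $(Z,X)$ from the $g$-slots and $(Z',X')$ from the $h$-slots are regular. By (3), only admissible tuples contribute to $Jf$.

Fix $A$ and $B$, and split the admissible part $T'_{\rm adm}$ into pieces $T''$ according to $(Z,X,Z',X')$. Each piece contributes its own character in $\alpha,\gamma$, multiplied by
$$\frac1{\sqrt{a!\,b!}}\sum_{y\text{ distinct}}S_y\prod_{i\le a}\beta_{y_i}\prod_{i>a}\overline\beta_{y_i},\qquad S=\big(\Phi_{Z,X}^{\otimes a}\otimes\overline\Phi_{Z',X'}^{\otimes b}\big)T''.$$
By the symmetry of $S$, this function has squared norm $\sum_{y\text{ distinct}}|S_y|^2$. Lemma 4.1 yields
$$(1-3\tau)\,\mathbb E\|T'_{\rm adm}\|^2\le\|Jf\|^2\le1+2\tau .$$
It remains to show that the other tuples have expected weight at most $\Delta(f)^2+4\tau$ under $|T'|^2$.

Let $W$ be a Hadamard matrix times $D_\xi$, and let $v=(v_{kl})$ be a fixed array with entries in a Hilbert space. Since $q\ge3$, the characters $\xi_k\xi_l$ for $k\le l$ are distinct. So are the characters $1$ and $\xi_k\overline\xi_l$ for $k\ne l$. Thus
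$$\mathbb E\|((W\otimes W)v)_{uu'}\|^2\le\frac{2\|v\|^2}{N^2}\quad\text{for all }u,u', \tag{11}$$
$$\sum_u\mathbb E\|((W\otimes\overline W)v)_{uu}\|^2\le\frac1N\Big\|\sum_kv_{kk}\Big\|^2+\frac{\|v\|^2}N. \tag{12}$$

Unitaries that act on indices not involved in an event do not change its weight, and may be omitted. By (11) and (12), the tuples with two equal rows or two equal columns have expected weight at most $\Delta(f)^2+2t^2/N$.

Suppose next that one of the two pairs is not regular. Vectors $\phi_{zx}$ with the same $z$ are orthonormal, so bounding the operator norm by the Frobenius norm gives
$$\sum|\langle\phi_{z_ix_k},\phi_{z_jx_l}\rangle|^2>\theta^2 .$$
Here the sum is over slots $i,j,k,l$ of the same type with $i\ne j$, and it has at most $t^4$ terms. For fixed columns, each term sums to $N$ over $(z_i,z_j)$. Condition on $B$ and apply (11) to these two rows. Each term then has expected mean at most $2/N$ under $|T'|^2$. By Markov's inequality, these tuples have expected weight at most $2t^4/(\theta^2N)=2\tau$. ∎

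**Lemma 4.6.** *For each query type and each $\chi$ of degree less than $t$,*
$$\|OJ\chi-JL\chi\|\lesssim\sqrt\tau\,\|\chi\|+\Delta(L\chi).$$

*Proof.* Let $O=U$ or $O=U^T$. In the other two cases the roles of $+1$ and $-1$ are exchanged.

First let $\chi$ have bidegree $(a,b)$, and put $\hat\chi=\chi(\sqrt NU,\sqrt N\,\overline U)$. Then $JL\chi=Q_{a+1,b}O\hat\chi$. A character of $\hat\chi$ has at most $a+b$ nonzero exponents in each of $\alpha,\beta,\gamma$. In these variables, $O$ multiplies it by factors $\alpha_x\beta_y\gamma_z$.

The product can survive $Q_{a+1,b}$ only if $x,y,z$ are new positions. In that case the original character survives $Q_{a,b}$, because regularity passes to subsets. Hence $JL\chi=Q_{a+1,b}\,OJ\chi$. Since $O$ is unitary, Lemma 4.5 and (4) give
$$\|OJ\chi-JL\chi\|^2=\|J\chi\|^2-\|JL\chi\|^2\le C\tau\|\chi\|^2+\Delta(L\chi)^2 .$$

In every character of this error term, the numbers of exponents $+1$ and $-1$ of $\alpha$ differ from $a$ and $b$ by at most one. For general $\chi$, each character therefore occurs in the errors of at most nine bidegrees, and the claim follows by summation. ∎

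#### 4.4.3 Completing the proof

Let $\psi=\psi_0+R\varphi$ be as in Lemma 4.4. Apply Lemma 4.6 to $\psi_0$ with the query $O$, and to $\varphi$ with the query $O^*$. This gives
$$\|OJ\psi_0-JL\psi_0\|+\|OJR\varphi-J\varphi\|\lesssim\sqrt\tau .$$
By (9) and Lemma 4.4, the vector $L\psi_0+\varphi$ is within $O(t/N)$ of $V\psi$. Since $J$ is bounded, every harmonic $\psi$ of degree less than $t$ satisfies
$$\|OJ\psi-JV\psi\|\lesssim\sqrt\tau\,\|\psi\|.$$

Let $\Psi_k$ and $\psi_k$ be the true state and the model state after $k$ queries, and put $d_k=\|\Psi_k-J\psi_k\|$. Then $d_0=0$. Each $\psi_k$ is harmonic, so Lemma 4.5 gives $\|\psi_k\|\le2(1+d_k)$. Thus $d_{k+1}\le d_k+C\sqrt\tau(1+d_k)$, and $d_t\lesssim t\sqrt\tau$. By (5), (6) and Lemma 4.5,
$$\|\rho(\Psi_t)-\rho(\psi_t)\|_{\rm tr}\lesssim t\sqrt\tau=t^2N^{-1/6}.$$
Lemma 4.2 finishes the proof. ∎

### 4.5 Proof of Theorem 2.4

Put $\nu=m/N$, $\kappa=p^2/N$ and $\lambda=\log N$. Let $y_0=x$ and $y_l=HD_ly_{l-1}$, and write $\mathbb E_l$ for the expectation over $\xi^{(l)}$. For $0\le l<r$ define
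$$S_l=\sup_{a_{l+1},\dots,a_r\in K}\|PHD_{a_r}\cdots HD_{a_{l+1}}y_l\| .$$

#### 4.5.1 The last round

Condition on $z=y_{r-1}$. The projection $Q=H^*P^*PH$ has constant diagonal $\nu$. Hence $\nu Y_r=\xi^TB\xi$, where $\xi=\xi^{(r)}$ and $B$ is the off-diagonal part of $B'=D_z^*QD_z$.

Decoupling [21, Theorem 6.1.1] replaces one copy of $\xi$ by an independent one, at the cost of a factor $4$. Two applications of Theorem 3.1 then bound the conditional $L_p$ norm of $\xi^TB\xi$ by a constant times
$$\sqrt p\,\|B\|_F+\sup_{a,b\in K}|a^TBb| .$$

We have $\|B\|_F^2\le\sum_{i,k}|z_i|^4|Q_{ik}|^2=\nu\|z\|_4^4$. Also $|a^TB'b|\le S_{r-1}^2$ for $a,b\in K$. The same bound holds for the diagonal of $B'$, by averaging over simultaneous sign changes of $a$ and $b$. Let $f_l$ be the $L_{2p}$ norm of $N^{1/4}\|y_l\|_4$. We obtain
$$\|Y_r\|_{L_p}\lesssim\sqrt{p/m}\;f_{r-1}^2+\nu^{-1}\|S_{r-1}\|_{L_{2p}}^2. \tag{13}$$

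#### 4.5.2 Bounding the $\ell_4$ norms

We have $\mathbb E_l\|y_l\|_4^4\le3/N$, and interpolation gives $\|Hv\|_4\le N^{-1/4}\|v\|_{4/3}$. For $a\in K$ and a unit vector $y$, Hölder's inequality gives
$$\|D_ay\|_{4/3}\le\min\{p^{1/4},\sqrt p\,\|y\|_4\}.$$
By Theorem 3.1, $f_1\lesssim p^{1/4}$ and $f_l\lesssim1+\kappa^{1/4}f_{l-1}$. Hence $f_{r-1}^2\lesssim1+\sqrt{p\kappa^{2j-1}}$.

The quantity $\sqrt{p/m}\sqrt{p\kappa^{2j-1}}$ equals $\kappa^j\sqrt{N/m}$. Since $\kappa\le1$, it is also at most $p/m+p\kappa^j$. So the first term of (13) is $O(\sqrt{p/m}+\Lambda)$.

#### 4.5.3 Completing the proof

For $l\ge1$, $S_l$ is a seminorm in $\xi^{(l)}$ whose supremum over $K$ is $S_{l-1}$. Iterating Theorem 3.1 gives
$$\|S_{r-1}\|_{L_{2p}}\lesssim S_0+\sum_{l=1}^{r-1}\|\mathbb E_lS_l\|_{L_{2p}} .$$
By (2), $\|PHD_a\|^2\le\min\{1,\nu p\}$ and $\|D_aHD_b\|^2\le\kappa$ for $a,b\in K$. Grouping $a_1,\dots,a_{2j}$ into consecutive pairs yields $S_0^2\le\nu\Lambda$.

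Let $l\ge1$. By Hoeffding's inequality, $\mathbb E_l\|y_l\|_\infty\lesssim\sqrt{\lambda/N}$, and the $L_{2p}$ norm of $\|y_l\|_\infty$ is $O(\sqrt{p\lambda/N})$. Since $\|D_ay_l\|\le\sqrt p\,\|y_l\|_\infty$, we get
$$\nu^{-1}(\mathbb E_lS_l)^2\lesssim p\lambda/m .$$
If $l\le r-2$, the additional factor $\|PHD_{a_r}\|^2\le\nu p$ also gives the bound $O(\kappa\lambda)$.

For $l=r-1$ we use $S_{r-1}\le\sqrt p\,\|PHD_z\|$ and
$$PHD_z=\sum_k\xi^{(r-1)}_kA_k,\qquad A_k=(y_{r-2})_k\,PHD_{He_k}.$$
The $A_k$ are pairwise orthogonal, because $Q$ has constant diagonal. They satisfy $\|A_k\|_F^2=\nu|(y_{r-2})_k|^2$ and $\sum_k\|A_k\|^2=1/N$. Theorem 3.2 gives
$$\nu^{-1}(\mathbb E_{r-1}S_{r-1})^2\lesssim p/m+p\lambda^3\|y_{r-2}\|_\infty^2 .$$

As $r-2\ge1$, we conclude for every $1\le l\le r-1$ that
$$\nu^{-1}\|\mathbb E_lS_l\|_{L_{2p}}^2\lesssim\frac pm+\min\Big\{\frac{p\lambda}m,\ \kappa\lambda^4\Big\}\le\frac pm+\sqrt{\frac pm\,\kappa\lambda^5}\le2\sqrt{\frac pm}.$$
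Substituting into (13) proves the theorem. ∎

## 5 Lower bounds

**Proposition 5.1.** *For every $H$, a forward algorithm with two queries has advantage bounded away from zero against $U_2$. For the Walsh–Hadamard matrix and large $N$, so does a strong algorithm with six queries against $U_3$.*

*Proof.* The vector $D_2HD_1e_x$ equals $\xi^{(2)}/\sqrt N$, up to a phase and a known diagonal unitary that depends on $x$. Query $e_1$ and $e_2$, undo the known unitaries, and test whether the result is symmetric. This test always accepts $U_2$. For a Haar unitary, the two vectors have expected squared overlap at most $1/(N-1)$, so it accepts with probability at most $2/3$.

For the second claim, let $Z_a$ be the diagonal matrix with entries $(-1)^{\langle a,x\rangle}$. Put $Z_a'=M^*Z_aM$, with $M$ as in (3). The matrix $X_a=HZ_aH$ is a permutation, and
$$Z_aZ_a'=D_\alpha^*H\,(X_aD_\beta^*X_aD_\beta)\,HD_\alpha .$$
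The bracket is diagonal, so these matrices commute for all $a$. For distinct nonzero $a,b$, their group commutator $Z_aZ_a'Z_bZ_{a+b}'Z_aZ_b'Z_b$ is therefore the identity.

If $M$ is Haar distributed instead, the normalized trace of this word tends to zero in probability, by Voiculescu's asymptotic freeness theorem [12]. Applying the word to half of a maximally entangled state distinguishes the two cases. ∎

**Proposition 5.2.** *Let $q=2$, let $H$ be the Walsh–Hadamard matrix, and let $\Omega$ consist of the first $m\le N/2$ coordinates, with $m$ a power of two. Let $2\le p\le\min\{m,\sqrt N\}$. Put $\mathcal E=\sqrt{p/m}+\Lambda$ if $r\ge3$ is odd, and $\mathcal E=p^2/m$ if $r=2$. Then some unit vector $x$ satisfies*
$$\|Y_r\|_{L_p}\ge c(r)\,\mathcal E\quad\text{and}\quad\mathbb P\big(|Y_r|\ge c(r)\,\mathcal E\big)\ge e^{-C(r)p}.$$

*Proof.* The variable $Y_r$ is a polynomial of degree $2r$ in the signs, so $\|Y_r\|_{L_{2p}}\le3^r\|Y_r\|_{L_p}$ by Bonami's inequality [8]. By the Paley–Zygmund inequality, the first claim implies the second.

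If $x$ is uniform on the real sphere, then $\nu Y_r$ is distributed as $(\chi_m^2-\nu\chi_N^2)/\chi_N^2$. Here $\chi_m^2$ consists of $m$ of the summands of $\chi_N^2$. The ratio is independent of its denominator. The numerator has $L_p$ norm $\gtrsim\sqrt{pm}$ and the denominator has $L_p$ norm $\lesssim N$. This gives the term $\sqrt{p/m}$ for some $x$.

For the other terms, identify $[N]$ with $\mathbb F_2^n$, and let $s\in(p/2,p]$ be a power of two. Choose a subspace $W$ of size $s$ as follows. For odd $r$, $W^\perp$ consists of the first $N/s$ coordinates. For $r=2$, $W$ consists of the first $s$ coordinates.

Put $W_l=W$ for odd $l$ and $W_l=W^\perp$ for even $l$. Let $u_l$ be the indicator vector of $W_l$, normalized in $\ell_2$, so that $Hu_l=u_{l+1}$. Take $x=u_1$.

Let $\tilde Y=\prod_l(I-\mathbb E_l)Y_r$. Then $\|\tilde Y\|_{L_p}\le2^r\|Y_r\|_{L_p}$. The variable $\tilde Y$ is computed from $xx^T$ by applying the maps $\Sigma\mapsto H\operatorname{off}(D_l\Sigma D_l)H$ in turn, where $\operatorname{off}$ deletes the diagonal, and then taking $\nu^{-1}$ times the trace over $\Omega$.

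Put $a_l=\sqrt s\,u_l\in K$, and consider the probability density
$$w=\prod_{l,i}\big(1+a_{l,i}\,\xi^{(l)}_i\big).$$
We have $\mathbb Ew^2\le e^{rp}$, and hence $\|w\|_{L_{p/(p-1)}}\le e^r$. The value $\mathbb E[w\tilde Y]$ is obtained by replacing each $D_l$ with $D_{a_l}$. Now
$$\big(H\operatorname{off}(u_lu_l^T)H\big)_{ik}=(u_{l+1}u_{l+1}^T)_{ik}-N^{-1}\mathbf 1_{i+k\in W_{l+1}},$$
and on $W_{l+1}\times W_{l+1}$ this matrix equals $(1-|W_l|^{-1})u_{l+1}u_{l+1}^T$. It follows that
$$\mathbb E[w\tilde Y]=\Big(\frac{s^2}N\Big)^{\lfloor r/2\rfloor}\prod_{l<r}\Big(1-\frac1{|W_l|}\Big)\cdot\Big(\frac{|\Omega\cap W_{r+1}|}{\nu\,|W_{r+1}|}-1\Big).$$
The last factor is $\min\{s,N/m\}-1$ for odd $r$, and $N/m-1$ for $r=2$. Hölder's inequality completes the proof. ∎

Thus two rounds cannot give the optimal embedding dimension for these sets $\Omega$. For three rounds and $m\le N/p$, a distortion of order $p^3/N$ occurs with probability at least $e^{-Cp}$, so the exponent $1/3$ in Corollary 2.5 cannot be increased.

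## 6 Conclusions and implications for pseudorandom unitaries

Three rounds of (1) are necessary and sufficient both for pseudorandomness under forward queries and for optimal embeddings with a fixed set of coordinates. In particular, pseudorandom unitaries require neither a pseudorandom permutation nor a random Clifford unitary. By Theorem 2.2(b) with $q=4$, five layers of phases $i^{f(x)}$, separated by Hadamard gates, are secure against all four query types.

Some quantitative questions remain open. For strong algorithms and the Walsh–Hadamard matrix, the minimal number of rounds is four or five, and we do not determine which. We also do not claim that the powers of $t$ and $N$ in Theorem 2.2 are optimal.
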